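\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{exam}[theorem]{Example}
\newtheorem{defnot}[theorem]{Definitions and Notations}
\theoremstyle{remark}
\newtheorem{remk}[theorem]{Remark}

\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\he}{ht}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rad}{rad}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gP}{\mathfrak P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
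\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\rH}{\mathrm H}
\newcommand{\tH}{\widehat{\mathrm H}}
\newcommand{\kO}{\mathcal O}
\newcommand{\iso}{\simeq}

\title[Modular quotient singularities]{On Cohen--Macaulay modules over modular quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\tableofcontents

\section*{Introduction}

A singularity is called \emph{Cohen--Macaulay finite} if it has finitely many indecomposable (maximal) Cohen--Macaulay modules. It is called \emph{tame} if there are infinitely many, but those of each rank lie in finitely many one-parameter families. The known singularities of these two kinds make up short lists.
\begin{itemize}
\item For reduced curves both classes were determined in \cite{dg} and the papers cited there.
\item A normal surface singularity of characteristic $0$ is finite exactly when it is a quotient singularity \cite{her,esn,aus}. Drozd, Greuel and Kashuba \cite{dgk} proved that the other log-canonical ones are tame. See \cite{br} for the converse in the Gorenstein case, and \cite{bud} for non-isolated singularities.
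\item The finite hypersurfaces are the simple ones \cite{kno,bgs}, and those of type $\mathrm T_{pqr}$ are tame \cite{dgk}.
\item In dimension at least $3$, Auslander and Reiten \cite{ar} found two finite Cohen--Macaulay rings which are not hypersurfaces. These remain the only known ones (see \cite{lw,kt}). One of them, $k[[x,y,z]]^{\pm1}$, is the only finite quotient singularity of dimension at least $3$ in characteristic $0$.
\end{itemize}
Moreover, a Cohen--Macaulay ring of finite type is an isolated singularity \cite{aus2}, and it is conjectured in \cite{dgk} that, in characteristic $0$, a singular locus of dimension greater than $1$ forces wildness.

In all these statements the ring itself is Cohen--Macaulay. This leaves out most quotients $R=S^G$ of a power series ring $S$ by a group whose order is divisible by the characteristic $p$ (see \cite{es,kem}). A normal singularity may have no Cohen--Macaulay module at all \cite{oai}, but such a quotient always has one, namely $S$. So one can ask for a classification.

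We show that modular quotients give infinite series of finite and of tame singularities in higher dimension. The main results are the following.
\begin{itemize}
\item Let $G\subset\GL_n(k)$ be a finite group without reflections, where $n\ge3$ and $k$ is algebraically closed of any characteristic. Then $k[[x_1,\dots,x_n]]^G$ is Cohen--Macaulay finite if and only if either $n=3$ and $G=\{\pm1\}$, or $G$ is a $p$-group without bireflections. In the second case $S$ is the \emph{only} indecomposable Cohen--Macaulay module, although the singular locus can have arbitrarily large dimension (Theorem~\ref{linear}).
\item For every $p$ and every $n\ge3$, the normal isolated singularities of dimension $n$ with exactly one indecomposable Cohen--Macaulay module depend on arbitrarily many parameters (Theorem~\ref{moduli}).
\item For the multiplicative invariants of a $p$-group acting on $\ZZ^n$, $n\ge3$, freely outside $0$, we list all indecomposable Cohen--Macaulay modules (Theorem~\ref{mult}). Cyclic groups give finite singularities, among them Totaro's terminal threefold \cite{tot}. Quaternion groups give \emph{tame} isolated singularities in all dimensions divisible by $4$ (Corollary~\ref{types}).
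\end{itemize}
The new rings are not Cohen--Macaulay. So they do not contradict the conjectures of \cite{dgk}, which we do not address. They show that the picture described above depends on that hypothesis. We know of no earlier classification of Cohen--Macaulay modules over a normal ring which has such modules but is not Cohen--Macaulay itself.

The common source of these results is Theorem~\ref{corr}. For a $p$-group acting freely in codimension $2$, it identifies Cohen--Macaulay $R$-modules with cohomologically trivial equivariant free $S$-modules. The comparison of group cohomology with depth in its proof comes from modular invariant theory \cite{es,kem,lp}, where it is used to bound the depth of $R$. Here we apply it to an arbitrary reflexive $R$-module.

\section{Generalities}\label{sec1}

\begin{defnot}\label{dn}
\begin{itemize}
\item The field $k$ is algebraically closed, of characteristic $p>0$ unless stated otherwise. We put $S=k[[x_1,\dots,x_n]]$ and denote its maximal ideal by $\gm$.
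\item $G$ is a finite group of $k$-automorphisms of $S$, and $R=S^G$. This is a complete normal local domain, and $S$ is finite over it. The \emph{trace} of $s\in S$ is $\Tr s=\sum_{g\in G}gs$.
\item For $g\in G$, the ideal $I_g$ is generated by all $gs-s$. We say that $G$ \emph{acts freely in codimension} $c$ if $\he I_g>c$ for all $g\ne1$.
\item $\La=S*G$ is the skew group ring. A \emph{lattice} is a $\La$-module which is free of finite rank over $S$. The Krull--Schmidt theorem holds for finitely generated modules over $\La$ and over $R$.
\item $\CM(R)$ is the category of finitely generated $R$-modules of depth $\dim R$, together with $0$. Its objects are called \emph{Cohen--Macaulay modules}. They are reflexive, and $\depth M_\gp=\he\gp$ for each non-zero $M\in\CM(R)$ and each prime $\gp$.
\item A \emph{family} based on a $k$-algebra $A$ is a finitely generated $R\otimes A^{\mathrm{op}}$-module $\mathcal M$, flat over $A$, such that $\mathcal M\otimes_AL\in\CM(R)$ for all finite dimensional $L$. It is \emph{strict} if the functor $\mathcal M\otimes_A-$ preserves indecomposability and non-isomorphism of such $L$.
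\item As in \cite{dgk}, $R$ is \emph{finite} if $\CM(R)$ has finitely many indecomposables. It is \emph{tame} if it is not finite and, for each rank, almost all indecomposables are fibres of finitely many families based on smooth curves. It is \emph{wild} if it has a strict family based on every finitely generated algebra.
\item $\tH^i(G,-)$ denotes Tate cohomology.
\end{itemize}
\end{defnot}

We use the following standard fact \cite[Chapter VI, \S8]{bro}.

\begin{prop}\label{ct}
Let $G$ be a $p$-group and $X$ a $kG$-module of any dimension. The following are equivalent: $X$ is free; $\rH^1(G,X)=0$; $\tH^i(G,X)=0$ for all $i$.
\end{prop}

In particular, if two terms of a short exact sequence of $kG$-modules are free, so is the third, and a module of finite projective dimension is free.

\begin{lemma}\label{trace}
Let $G$ act on a commutative ring $A$, and define $\Tr$ and $I_g$ as above.
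\begin{enumerate}
\item $\Tr A$ annihilates $\tH^i(G,X)$ for every $A*G$-module $X$.
\item A prime $\gP\subset A$ containing $\Tr A$ contains $I_g$ for some $g\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Multiplication by $\Tr a$ is the sum of the conjugates of multiplication by $a$. Hence it factors through an induced module.

(2) Otherwise the homomorphisms $a\mapsto ga\bmod\gP$ are pairwise distinct. Their sum is then non-zero by Dedekind's lemma.
\end{proof}

Suppose that $G$ acts freely in codimension $1$, in any characteristic. Then $R\subset S$ is a Galois \'etale covering outside codimension $2$. By Galois descent, the functors
\begin{equation}\label{desc}
 M\longmapsto (S\otimes_RM)^{\vee\vee},\qquad E\longmapsto E^G
\end{equation}
are inverse equivalences between reflexive $R$-modules and finitely generated $\La$-modules which are reflexive over $S$. They preserve ranks. The next lemma is a variant of the results on finite extensions in \cite[Section 4]{dgk}.

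\begin{lemma}\label{sub}
Let $G$ act freely in codimension $1$, in any characteristic. If $S^G$ is finite, so is $S^H$ for every subgroup $H$.
\end{lemma}

\begin{proof}
Let $E_1,\dots,E_t$ correspond to the indecomposables of $\CM(S^G)$. Let $E$ be the $S*H$-module corresponding to an indecomposable $M\in\CM(S^H)$. Over $S^G$ the module $M$ is Cohen--Macaulay and isomorphic to $(\Ind_H^GE)^G$. So $\Ind_H^GE$ is a direct sum of copies of the $E_i$. As $E$ is a summand of the restriction of $\Ind_H^GE$ to $S*H$, it is a summand of the restriction of some $E_i$.
\end{proof}

\section{Cohen--Macaulay modules and lattices}\label{sec2}

In this section $G$ is a $p$-group acting freely in codimension $2$.

\begin{theorem}\label{corr}
The functor $E\mapsto E^G$ is an equivalence from the category of lattices which are free over $kG$ to $\CM(R)$.
\end{theorem}

\begin{proof}
Let $E\ne0$ and $M=E^G$ correspond to each other under \eqref{desc}. It is enough to prove two assertions:
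\begin{enumerate}
\item[(a)] if $E$ is free over $kG$, then $\depth E=\depth M$;
\item[(b)] if $M$ is Cohen--Macaulay, then $E$ is free over $kG$.
\end{enumerate}
Indeed, $E$ is a lattice exactly when its depth is $n$.

(a) Choose two-sided ideals $0=J_0\subset J_1\subset\dots\subset J_{|G|}=kG$ with one-dimensional quotients. Since $E$ is free over $kG$, we have isomorphisms of $R$-modules
$$
 J_iE/J_{i-1}E\iso (J_i/J_{i-1})\otimes_{kG}E\iso k\otimes_{kG}E ,
$$
and $J_1E=E^G$. So $E$ and $E/M$ have filtrations with all quotients isomorphic to $M$. If $d=\depth M$, their local cohomology vanishes in degrees less than $d$. Hence the non-zero $d$-th local cohomology of $M$ embeds into that of $E$, and $\depth E=d$.

(b) By Proposition~\ref{ct}, we must show that the finitely generated $R$-module $\rH^1(G,E)$ is zero. Suppose not, and let $\gp$ be a minimal prime of its support. By Lemma~\ref{trace}, $\he\gp\ge3$. Let $Z$ and $B$ be the modules of $1$-cocycles and $1$-coboundaries. Localize at $\gp$ the exact sequences
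$$
 0\to B\to Z\to \rH^1(G,E)\to0,\qquad 0\to M\to E\to B\to0 .
$$
The module $Z$ is torsion free, $E_\gp$ has depth at least $2$, and $\rH^1(G,E)_\gp$ has finite length. So local cohomology gives embeddings
$$
 \rH^1(G,E)_\gp\hookrightarrow \rH^1_\gp(B_\gp)\hookrightarrow \rH^2_\gp(M_\gp).
$$
The last module is zero, since $\depth M_\gp\ge3$. This is a contradiction.
\end{proof}

The lattice $\La$ is free over $kG$, and $\La^G\iso S$. As the ring $\La$ is local, $S$ is an indecomposable $R$-module. Whether there are others is decided on the closed fibre.

\begin{corol}\label{one}
Suppose that $E/\gm E$ is free over $kG$ for every lattice $E$ which is free over $kG$. Then every Cohen--Macaulay $R$-module is a direct sum of copies of $S$.
\end{corol}

\begin{proof}
Lift a $kG$-basis of $E/\gm E$ to elements $e_1,\dots,e_r$ of $E$. By Nakayama's lemma the elements $ge_j$ form an $S$-basis. So $E\iso\La^r$ and $E^G\iso S^r$.
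\end{proof}

\section{Linear actions}\label{sec3}

Let $G\subset\GL(V)$, $\dim V=n$, and let $S$ be the completed local ring of $V$ at $0$. Then $\he I_g=\rk(g-1)$. We call $g$ a \emph{reflection} if this rank is $1$, and a \emph{bireflection} if it is $2$. In this section we also allow characteristic $0$, where ``$p$-group'' means the trivial group.

\begin{prop}\label{unip}
If $G$ is a $p$-group without reflections and bireflections, then $S$ is the only indecomposable Cohen--Macaulay $R$-module.
\end{prop}

\begin{proof}
Choose linear coordinates with $gx_i-x_i\in(x_1,\dots,x_{i-1})$ for all $g$ and $i$. Let $E$ be a lattice which is free over $kG$, and put $E_i=E/(x_1,\dots,x_i)E$. Multiplication by $x_i$ on $E_{i-1}$ is injective and commutes with $G$, and its cokernel is $E_i$. By Proposition~\ref{ct} and induction, all $E_i$ are free over $kG$. As $E_n=E/\gm E$, Corollary~\ref{one} applies.
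\end{proof}

For groups of order prime to $p$ the answer is due to Auslander and Reiten \cite{ar}. We need only the cyclic case. We include a proof, based on Horrocks' construction \cite{hor}, to make clear that it holds in every characteristic.

\begin{prop}\label{cyc}
Let $n\ge3$, and let $H\subset\GL(V)$ be a cyclic group without reflections, of order $\ell\ge2$ invertible in $k$. If $S^H$ is finite, then $n=3$ and $H=\{\pm1\}$.
\end{prop}

\begin{proof}
Choose the $x_i$ to be eigenvectors, of weights $w_i\in\ZZ/\ell$. Then $S*H$-modules are $\ZZ/\ell$-graded $S$-modules, and invariants are elements of weight $0$. Call an object $X$ of the bounded derived category of such modules \emph{admissible} if its cohomology has finite length, lies in degrees $1,\dots,n-2$, and has no part of weight $0$.

Represent $X$ by a bounded complex $F$ of graded free modules of finite rank. Put $F'=(F^0\to F^1\to\cdots)$ and $E=\ker(F^0\to F^1)$. The module $E$ is reflexive, and there is an exact triangle $E\to F'\to X$. The local cohomology of $F'$ vanishes in degrees less than $n$. Therefore
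$$
 \tau_{<n}\mathbf R\Gamma_\gm(E)\iso X[-1].
$$
In particular $E^H$ is Cohen--Macaulay. The left side is additive in $E$. So, if $S^H$ is finite, all admissible objects are direct sums of objects from a finite list. We show that this fails outside the stated case.

Let $\ell\ge3$. Form a bipartite graph with vertices $j'$ and $j''$ for $j\in\ZZ/\ell$, $j\ne0$. For each $i$, join $j'$ to $(j+w_i)''$ whenever both exist. There are $2(\ell-1)$ vertices and at least $3(\ell-2)$ edges, so there is a cycle if $\ell\ge4$. If $\ell=3$, either two weights coincide and there is a double edge, or the weights are $0,1,2$ and there are four edges on four vertices. Again there is a cycle. Take its vertices as a basis of a module $Y_\lambda$, $\lambda\in k^*$, with $j'$ and $j''$ of weight $j$. Let the $x_i$ act along the edges of the cycle, from the vertices $j'$ to the vertices $j''$, with coefficient $\lambda$ on one edge and $1$ on the others. The graded components of $Y_\lambda/\gm Y_\lambda$ and $\gm Y_\lambda$ have dimension at most $1$, so $\lambda$ is an isomorphism invariant. Thus the $Y_\lambda[-1]$ are infinitely many admissible objects of the same length.

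Let $\ell=2$, and let $a\ge2$ be the number of variables of weight $1$. Denote by $k_-$ the simple module of weight $1$. If $n\ge4$, the space $\Ext^2_{S*H}(k_-,k_-)$ has dimension $\binom a2+\binom{n-a}2\ge2$. Its elements, up to scalars, classify the objects with cohomology $k_-$ in degrees $1$ and $2$. These are admissible, and there are infinitely many. If $n=3$ and $a=2$, let $x_3$ be the invariant variable. The modules $k[x_3]/(x_3^j)$, placed in weight $1$ and degree $1$, are infinitely many indecomposable admissible objects.
\end{proof}

\begin{theorem}\label{linear}
Let $n\ge3$, and let $G\subset\GL(V)$ be a finite group without reflections. Then $R=S^G$ is Cohen--Macaulay finite if and only if one of the following holds:
\begin{enumerate}
\item $G$ is a $p$-group without bireflections;
\item $n=3$, the characteristic is not $2$, and $G=\{\pm1\}$.
\end{enumerate}
In case {\rm(1)} the only indecomposable Cohen--Macaulay module is $S$.
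\end{theorem}

\begin{proof}
Case (1) is Proposition~\ref{unip}. The ring in case (2) is finite by \cite{ar}; see also \cite[Chapter 16]{lw}.

Suppose that $R$ is finite. We claim that $G$ has no bireflection of order $p$. Let $H$ be generated by one. Ellingsrud and Skjelbred \cite{es} proved that $\depth S^H\ge\min(n,\dim V^H+2)$, so the ring $S^H$ is Cohen--Macaulay. By purity of the branch locus it is singular along the image of $V^H$, which has dimension $n-2>0$. A complete Cohen--Macaulay local ring of finite type is an isolated singularity \cite{aus2}. So $S^H$ is not finite, contrary to Lemma~\ref{sub}.

If $G$ is a $p$-group, it follows that $G$ has no bireflection, since a suitable power would be a bireflection of order $p$. Otherwise $G$ has non-trivial elements of order invertible in $k$. By Lemma~\ref{sub} and Proposition~\ref{cyc}, $n=3$ and each of them equals $-1$. An element $g\in\GL_3(k)$ of order $p$ has $\rk(g-1)\le2$, so it does not lie in $G$. Hence $G=\{\pm1\}$.
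\end{proof}

\begin{exam}\label{vect}
Let $G\ne1$ be any $p$-group and $W$ a faithful $kG$-module. Then $V=W^3\oplus k^m$ satisfies condition (1). By purity, $R$ is singular along the image of $V^G$, which has dimension at least $m+3$. So a normal ring with one indecomposable Cohen--Macaulay module can have a singular locus of arbitrarily large dimension. The simplest instance is the symmetric square of a smooth threefold in characteristic $2$, at a point of the diagonal.
\end{exam}

\section{Isolated singularities with one indecomposable module}\label{sec4}

A $p$-group acting linearly always has a fixed line. Non-linear actions can have an isolated fixed point, and for them we need a substitute for the triangular coordinates of Proposition~\ref{unip}.

\begin{prop}\label{deep}
Let $G$ be a $p$-group acting freely in codimension $2$, and let $y_1,\dots,y_n\in R$ be a system of parameters. Suppose that $G$ acts trivially on $S/(a_1,\dots,a_n)$ for some regular sequence $a_1,\dots,a_n$ contained in $\gm\cdot(y_1,\dots,y_n)$. Then $S$ is the only indecomposable Cohen--Macaulay $R$-module.
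\end{prop}

\begin{proof}
Put $B=S/(a)$ and $C=S/(y)$. Write $a_j=\sum_ia_{ji}x_i$ with $a_{ji}\in(y)$. Let $K_B$ and $K_C$ be the Koszul complexes on $x_1,\dots,x_n$ over $B$ and $C$, with exterior generators $e_i$. By Tate \cite{tat}, a free resolution $T$ of $k$ over $B$ is obtained from $K_B$ by adjoining divided power variables $u_j$ with $du_j=\sum_ia_{ji}e_i$. These cycles vanish in $K_C$. So the projection $K_B\to K_C$ extends to a chain map $T\to K_C$ which kills all non-constant divided power monomials in the $u_j$. The composite $T\to K_C\to k$ is a quasi-isomorphism.

Let $E$ be a lattice which is free over $kG$. Then $X=E/(a)E$ is a free $B$-module on which $G$ acts $B$-linearly. Tensoring with $X$, we get maps of complexes of $kG$-modules
$$
 X\otimes_BT\longrightarrow X\otimes_BK_C\longrightarrow E/\gm E
$$
whose composite is a quasi-isomorphism. The terms of the middle complex are sums of copies of $E/(y)E$. This module is free over $kG$, because the $y_i$ are invariant and form a regular sequence on $E$. Thus, in the derived category, $E/\gm E$ is a summand of a bounded complex of free $kG$-modules. It has finite projective dimension, so it is free. Now apply Corollary~\ref{one}.
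\end{proof}

We apply this to the actions introduced by Artin \cite{art} for $p=n=2$ and by Lorenzini and Schr\"oer \cite{ls} in general. Let $P=k[[y_1,\dots,y_n]]$, and let $b=(b_1,\dots,b_n)$ be a regular sequence in the square of its maximal ideal. Put
$$
 S=P[x_1,\dots,x_n]\big/\bigl(x_i^p-b_i^{p-1}x_i-y_i\ \big|\ i=1,\dots,n\bigr).
$$
This ring is local, finite and free over $P$, and the $x_i$ generate its maximal ideal. So $S=k[[x_1,\dots,x_n]]$. The rule $x_i\mapsto x_i+b_i$ defines a $P$-automorphism of order $p$. Denote by $G$ the group which it generates, and put $R_b=S^G$.

\begin{theorem}\label{moduli}
Let $n\ge3$.
\begin{enumerate}
\item $R_b$ is a normal isolated singularity of dimension $n$. It has exactly one indecomposable Cohen--Macaulay module, which has rank $p$.
\item If $R_b\iso R_{b'}$ as $k$-algebras, then $P/(b)\iso P/(b')$.
\end{enumerate}
\end{theorem}

\begin{proof}
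(1) For $g\ne1$ the ideal $I_g$ equals $I=(b)S$. It is $\gm$-primary, so $R_b\subset S$ is \'etale outside the closed point. As $b_i\in(y)^2\subseteq\gm\cdot(y)$, Proposition~\ref{deep} applies with $a_i=b_i$.

(2) By purity, the punctured spectrum of $S$ is simply connected. So it is the universal covering of the punctured spectrum of $R_b$. Hence $R_b$ determines $S$ together with $G$, and so it determines the algebra
$$
 S/I=(P/(b))[x_1,\dots,x_n]/(x_i^p-y_i).
$$
The $p$-th powers in this algebra form the subalgebra $P/(b)$.
\end{proof}

Thus there are at least as many such singularities as artinian complete intersections of embedding dimension $n$. Those defined by forms of degree $d$ already depend on at least $n\binom{n+d-1}d-2n^2$ parameters.

Some condition on the ramification is needed in Proposition~\ref{deep}. Without it, an isolated quotient by a $p$-group can be wild.

\begin{exam}\label{wild}
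Let $G\subset(k,+)$ have order $p^3$ and let $n\ge3$. Let $c\in G$ act by $x_i\mapsto x_i/(1+cx_i)$ for all $i$. The fixed point is isolated. We claim that the lattice $L=x_1S$ is free over $kG$.

In one variable, $k((x))=xk[[x]]\oplus k[u]$, where $u=1/x$ and $G$ acts on $u$ by translations. The $kG$-module $k((x))$ is free by the normal basis theorem, so $xk[[x]]$ is free as well. Let $y_i=\prod_ggx_i$. The module $L/(y_2,\dots,y_n)L$ has a finite filtration with quotients $x_1k[[x_1]]$, so its Tate cohomology vanishes. Now remove the $y_i$ one at a time. At each step $y_i$ acts bijectively on the Tate cohomology groups, which are finitely generated over $R$ and hence zero by Nakayama's lemma. This proves the claim.

By Theorem~\ref{corr}, $W\mapsto(L\otimes_kW)^G$ is an exact functor from finite dimensional $kG$-modules to $\CM(R)$. The closed fibre of $L\otimes_kW$ is $W$, so this functor is given by a strict family based on $kG$. Since $kG$ is wild \cite{bd}, so is $R$.
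\end{exam}

\section{Cohen--Macaulay modules over multiplicative invariants}\label{sec5}

In this section $G\ne1$ is a $p$-group acting on $N=\ZZ^n$ in such a way that no $g\ne1$ has the eigenvalue $1$. Such a group is cyclic or generalized quaternion, and all these groups occur. Let $S$ be the completion of the group algebra $k[N]$ at its augmentation ideal. For $g\ne1$ the group $N/(g-1)N$ is finite and is killed by the order of $g$. So $k[N]/I_g$ is a finite dimensional local algebra. In particular, $R=S^G$ is an isolated singularity, and $G$ acts freely in codimension $2$ if $n\ge3$.

The crystallographic group $\Ga=N\rtimes G$ acts on $N_\RR=N\otimes\RR$, and $k\Ga=k[N]*G$. The torus $N_\RR/N$ has finitely many points with non-trivial stabilizer in $G$. Choose a set $\Sigma\subset N_\RR$, containing $0$, which represents the $G$-orbits of these points. For $x\in\Sigma$, the stabilizer $\Ga_x$ projects isomorphically onto the stabilizer $G_x$ of the class of $x$. For a finite dimensional $kG_x$-module $W$ put
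$$
 E(x,W)=S\otimes_{k[N]}\Ind_{\Ga_x}^\Ga W,\qquad M(x,W)=E(x,W)^G .
$$
Then $E(x,W)$ is a lattice of rank $[G:G_x]\dim W$, with closed fibre $\Ind_{G_x}^GW$. It is free over $\La$ if $W$ is free. Note that $E(0,k)=S$.

For a lattice $X$ and a $\La$-module $Y$ we write
$$
 \tH^i(X,Y)=\tH^i(G,\Hom_S(X,Y)).
$$
For $i>0$ this is $\Ext^i_\La(X,Y)$, and for $i=0$ it is $\Hom_\La(X,Y)$ modulo traces. It vanishes for all $i$ if $Y$ is free over $\La$. The next two lemmas adapt to lattices the computation of Farrell cohomology from finite subgroups \cite[Chapter X]{bro}. For stable categories of infinite groups, compare \cite{ms}.

\begin{lemma}\label{hom}
Let $x,x'\in\Sigma$. If $x\ne x'$, then $\tH^i(E(x,W),E(x',W'))=0$ for all $i$. If $x=x'$, this group is isomorphic to $\tH^i(G_x,\Hom_k(W,W'))$, and for $i=0$ the isomorphism is induced by the functor $E(x,-)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{trace}, the Tate cohomology of $G$ with values in a $k\Ga$-module is killed by a power of the augmentation ideal of $k[N]^G$. So it is unchanged by the flat extension from $k[N]^G$ to $R$, and we may compute over $k[N]$.

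Write $\Ind_{\Ga_x}^\Ga W=\bigoplus_{y\in\Ga x}W_y$, and similarly for $W'$. The group $N$ permutes the summands freely, with finitely many orbits. Hence
$$
 \Hom_{k[N]}\bigl(\Ind_{\Ga_x}^\Ga W,\Ind_{\Ga_{x'}}^\Ga W'\bigr)
 =\bigoplus_{(y,z)\in(\Ga x\times\Ga x')/N}\Hom_k(W_y,W'_z),
$$
and $G=\Ga/N$ permutes these summands. The map $(y,z)\mapsto z-y\in N_\RR$ is $G$-equivariant, and $G$ acts freely on $N_\RR\setminus\{0\}$. So the summands with $y\ne z$ form a free $kG$-module. Summands with $y=z$ occur only if $x=x'$, and then they form the module $\Ind_{G_x}^G\Hom_k(W,W')$. Its invariants are the maps induced by $G_x$-homomorphisms $W\to W'$. Shapiro's lemma finishes the proof.
\end{proof}

\begin{lemma}\label{dense}
Every lattice $E$ is a direct summand of a finite direct sum of lattices of the form $\La$ and $E(x,W)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{trace}(2), the ideal $\Tr S$ of $R$ contains a system of parameters $y_1,\dots,y_n$. Put $Y=E/(y)E$. Each $y_j$ kills all groups $\tH^i(X,-)$. Dividing $E$ by the $y_j$ one at a time, we see that
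\begin{equation}\label{inj}
 \tH^i(X,E)\longrightarrow\tH^i(X,Y)\quad\text{is injective for every lattice }X.
\end{equation}

Take the Voronoi decomposition of $N_\RR$ with respect to $N$ and a $G$-invariant metric, and subdivide it barycentrically. This is a $\Ga$-invariant triangulation with finitely many orbits of simplices, in which the stabilizer of a simplex fixes it pointwise. A non-trivial element of $\Ga$ has at most one fixed point, so only vertices can have non-trivial stabilizers. Let $C_\bullet$ be the chain complex with coefficients in $k$. Then $C_\bullet\otimes_kY$, with the diagonal action of $\Ga$, is a resolution of $Y$. Its terms are finite sums of modules $\Ind_{\Ga_c}^\Ga Y$, where $\Ga_c$ is the stabilizer of a simplex $c$. Applying $S\otimes_{k[N]}-$, we get an exact sequence
$$
 0\to P_n\to\dots\to P_1\to F\to Y\to0 ,
$$
where the $P_j$ are free over $\La$, and $F$ is a sum of lattices $\La$ and $E(x,W)$.

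Since $\Ext^i_\La(E,P_j)=0$ for $i>0$, the projection $E\to Y$ lifts to a map $\alpha:E\to F$. The map $\iota:E\to\La\otimes_SE$, $e\mapsto\sum_gg\otimes g^{-1}e$, is $\La$-linear and splits over $S$. So the cokernel $X$ in
$$
 0\longrightarrow E\xrightarrow{(\alpha,\iota)}F\oplus(\La\otimes_SE)\longrightarrow X\longrightarrow0
$$
is a lattice. The class of this sequence in $\tH^1(X,E)$ is killed by $\alpha$, so its image in $\tH^1(X,Y)$ is zero. By \eqref{inj}, the sequence splits.
\end{proof}

\begin{theorem}\label{mult}
\begin{enumerate}
\item The indecomposable lattices are $\La$ and the lattices $E(x,W)$, where $x\in\Sigma$ and $W$ runs through the isomorphism classes of indecomposable non-free $kG_x$-modules. They are pairwise non-isomorphic.
\item Let $n\ge3$. The indecomposable Cohen--Macaulay $R$-modules are $S$ and the modules $M(x,W)$, where $x\in\Sigma\setminus\{0\}$ and $W$ is as in {\rm(1)}. They are pairwise non-isomorphic, and
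$$
 \rk M(x,W)=[G:G_x]\dim W .
$$
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $W$ be indecomposable and not free. The sum of the elements of $G_x$ kills $W$, so the sum of the elements of $G$ kills the closed fibre $\Ind_{G_x}^GW$ of $E=E(x,W)$. Thus this fibre has no free summand. In particular $E\not\iso\La$.

By Lemma~\ref{hom}, the ring $\tH^0(E,E)$ is the stable endomorphism ring of $W$, which is local. So if $E=E_1\oplus E_2$, the identity of one of the $E_i$ is a trace. By Higman's criterion the closed fibre of this $E_i$ is free over $kG$, hence zero. Therefore $E$ is indecomposable.

If $E(x,W)\iso E(x',W')$, Lemma~\ref{hom} shows that $x=x'$ and that $W$ and $W'$ are stably isomorphic, hence isomorphic. The list is complete by Lemma~\ref{dense} and the Krull--Schmidt theorem.

(2) We have $\rH^1(G,E(x,W))=\tH^1(E(0,k),E(x,W))$. By Lemma~\ref{hom}, this is zero for $x\ne0$. For $x=0$ it equals $\rH^1(G,W)$, which is non-zero as $W$ is not free. Now apply Proposition~\ref{ct} and Theorem~\ref{corr}.
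\end{proof}

\begin{corol}\label{types}
Let $n\ge3$. If $G$ is cyclic, then $R$ is Cohen--Macaulay finite. If $G$ is generalized quaternion, then $R$ is Cohen--Macaulay tame.
\end{corol}

\begin{proof}
A cyclic $p$-group has finitely many indecomposable modules, which gives the first assertion.

Let $G$ be generalized quaternion. Its group algebra in characteristic $2$ is tame and not of finite type \cite{bd}, and each $G_x$ is cyclic or generalized quaternion. The $2$-group $G$ fixes a non-zero point of $\frac12N/N$. So $G_x=G$ for some $x\ne0$, and $R$ is not finite.

For $x\ne0$ all lattices $E(x,W)$ are free over $kG$, so the functor $M(x,-)$ is exact. Hence $M(x,W)\iso B\otimes_{kG_x}W$, where the bimodule $B=M(x,kG_x)$ is free over $kG_x$. For each $d$, almost all indecomposable $kG_x$-modules of dimension $d$ are fibres of finitely many $kG_x$-$k[t]$-bimodules $\mathcal W$, free of finite rank over $k[t]$. The modules $B\otimes_{kG_x}\mathcal W$ are families based on $k[t]$. By Theorem~\ref{mult}, finitely many of them contain almost all indecomposables of a given rank.
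\end{proof}

\begin{exam}\label{lists}
\begin{enumerate}
\item Let $G$ have order $p$ and act on $N=\ZZ[\zeta_p]^m$ by multiplication, where $n=m(p-1)\ge3$. There are $p^m$ fixed points on $N_\RR/N$. So $R$ has $p^m-1$ indecomposable Cohen--Macaulay modules of each rank $1,\dots,p-1$, one of rank $p$, and no others.
\item For $p=2$ this is the quotient of the formal torus by inversion. It is the singularity of the Kummer variety of an ordinary abelian variety of dimension $n$. There are $2^n$ indecomposables. The case $n=3$ is Totaro's terminal singularity which is not Cohen--Macaulay \cite{tot}. It has seven indecomposables of rank $1$ and one of rank $2$.
\item Let the quaternion group of order $8$ act by left multiplication on $N=(\ZZ\oplus\ZZ i\oplus\ZZ j\oplus\ZZ ij)^m$, and let $p=2$. Then $R$ is a tame isolated singularity of dimension $4m$.
\end{enumerate}
\end{exam}

\begin{remk}
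For $n=2$ every reflexive $S$-module is free, so Theorem~\ref{mult}(1) describes all of $\CM(R)$. Rotations of order $2$, $3$ and $4$ give $5$, $7$ and $8$ indecomposables. Their ranks are the coefficients of the minimal imaginary roots of $\widetilde{\mathrm D}_4$, $\widetilde{\mathrm E}_6$ and $\widetilde{\mathrm E}_7$. In higher dimension the modules attached to $x=0$, among them $R$ itself, cease to be Cohen--Macaulay, and all the others remain.
\end{remk}

\section{Summary and conjectures}\label{sec6}

Table 1 collects the quotients by non-trivial $p$-groups treated above. None of these rings is Cohen--Macaulay. For the groups without reflections which are excluded by Theorem~\ref{linear}, we have only proved that the type is not finite.

\begin{table}[ht]
\begin{center}
Table 1. Quotients by $p$-groups in dimension $n\ge3$

\medskip
\begin{tabular}{|l||l|l|l|}
\hline
CM type & action & isolated & reference\\
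\hline\hline
one module & linear, free in codimension $2$ & no & \ref{linear}\\
\hline
one module & $x_i\mapsto x_i+b_i$ & yes & \ref{moduli}\\
\hline
finite & multiplicative, $G$ cyclic & yes & \ref{types}\\
\hline
tame & multiplicative, $G$ quaternion & yes & \ref{types}\\
\hline
wild & $x_i\mapsto x_i/(1+cx_i)$, $|G|=p^3$ & yes & \ref{wild}\\
\hline
\end{tabular}
\end{center}
\end{table}

The finite examples have no counterpart among threefolds of characteristic $0$.

\begin{prop}\label{zero}
Let $A$ be a complete normal local domain containing $\mathbb Q$, with $\depth A=2<\dim A$. If $\CM(A)\ne0$, then $A$ is not Cohen--Macaulay finite.
\end{prop}

\begin{proof}
Let $U$ be the punctured spectrum. By hypothesis there is a non-zero class $\xi\in\rH^1(U,\kO_U)$. It defines a locally split extension of $\kO_U$ by itself. Tensor this extension with an indecomposable $M\in\CM(A)$ and take sections over $U$. Since $\rH^0(U,M)=M$ and $\rH^1(U,M)=0$, we get an exact sequence
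$$
 0\to M\to M'\to M\to0
$$
in $\CM(A)$. Its class over $U$ is the image of $\xi$ in $\rH^1(U,\End_AM)$. This image is non-zero, because the trace divided by $\rk M$ splits the map $A\to\End_AM$. So $M'\to M$ is a non-split epimorphism, and $M$ is the sum of the images of non-invertible maps from indecomposables.

Suppose that there are finitely many indecomposables, and let $T$ be their direct sum. Then $T=\rad(\End_AT)\,T$, contrary to Nakayama's lemma.
\end{proof}

This proves the following conjecture in dimension $3$. We do not know whether it holds in higher dimension.

\begin{conjecture}
A complete normal local domain containing $\mathbb Q$ which has a finite, non-zero number of indecomposable Cohen--Macaulay modules is a Cohen--Macaulay ring.
\end{conjecture}

\end{document}
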